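\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}
\title{Sharp life span exponents for general systems\\ of nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider systems of fully nonlinear wave equations in $n\ge2$ space dimensions with data of size $\ve$, and prescribe arbitrarily which kinds of monomials may occur in each equation. We prove that the sharp life span exponent of the resulting class of systems is the value $\kappa$ of an explicit linear program. If $\kappa<\infty$, every system in the class has solutions up to time $\ve^{-\kappa}$, apart from a logarithmic factor, and some system in the class blows up at time $\ve^{-\kappa+o(1)}$. For complex systems with sufficiently many components, $\kappa$ is also the generic exponent. If $\kappa=\infty$, the life span is at least exponentially long, and a strict form of the same inequalities gives global existence. The exponents $1,2,6,18$ of the scalar theory, the last of which expresses the combined effect of Zhou and Han, are the case of one unknown.

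\par{\bf Keywords:} Fully nonlinear wave systems; Life span; Combined effect
\end{abstract}

\section{Introduction and Main Results}

The general theory of nonlinear wave equations asks how long the solution of $\Box u=F(u,Du,D_xDu)$ exists when the data are smooth, compactly supported and of size $\ve$, and one knows only which terms are missing from the Taylor expansion of $F$. Here $\Box=\p_t^2-\Delta$ and $D=(\p_t,D_x)$. For a scalar equation the sharp lower bounds of the life span are those of Table 1, up to constants; see Li and Zhou \cite{LZ} for proofs and history.

\begin{table}[ht]\centering
\caption{The scalar theory, by the order of vanishing of $F$}
\begin{tabular}{|c|l|l|c|}\hline
 & order $2$ & order $3$ & order $\ge4$\\ \hline
$n=2$ & $\ve^{-1}|\log\ve|^{-1/2}$ & $\ve^{-6}$ & $\infty$\\
 & $\ve^{-2}$ without $u^2$ & $\ve^{-18}$ without $u^3$ & \\
 & & $\exp(c\ve^{-2})$ without $u^3,u^4$ & \\ \hline
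$n=3$ & $\ve^{-2}$;\quad $\exp(c\ve^{-1})$ without $u^2$ & $\infty$ & $\infty$\\ \hline
$n=4$ & $\exp(c\ve^{-2})$;\quad $\infty$ without $u^2$ & $\infty$ & $\infty$\\ \hline
$n\ge5$ & $\infty$ & $\infty$ & $\infty$\\ \hline
\end{tabular}
\end{table}

The last entry to be proved sharp was Katayama's bound $\ve^{-18}$ \cite{Ka}. Zhou and Han \cite{ZH} showed that it is attained by $\Box u=uu_t^2+u^4$, although each of the two terms alone allows a much longer life span. Hidano, Wang and Yokoyama \cite{HWY} then found the region of global existence for $|u_t|^p+|u|^q$ when $n=2,3$.

In a system, such combined effects can pass through any number of unknowns. Critical curves and life spans have been studied for particular pairs of equations, for instance in \cite{AKT,DFW,DLW,HY}. Systems with no $u^2$ terms at all are treated in \cite{MM,MR} for $n\ge3$. Kadar \cite{Kad} proposed to decide global existence for semilinear systems by comparing decay rates at null and at timelike infinity, and proved existence and nonexistence for certain noncritical systems. We know of no result giving the life span for an arbitrary set of interactions. This paper determines its exponent.

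We consider the Cauchy problem
\begin{equation}\label{sys}
\left\{\begin{array}{l}
\Box u_i=F_i(u,Du,D_xDu_i),\qquad i=1,\dots,N,\quad x\in\R^n,\ n\ge2,\\[1mm]
t=0:\quad u=\ve f,\quad u_t=\ve g,\qquad f,g\in C_0^\infty .
\end{array}\right.
\end{equation}
The block $u_i$ takes values in $\R^{d_i}$ and $F$ is smooth. The $d_i\times d_i$ matrices obtained by differentiating $F_i$ with respect to a second derivative of $u_i$ are assumed symmetric. Let $T(\ve)$ be the life span of the smooth solution.

A monomial has \emph{type} $(a,b)\in\mathbb N_0^N\times\mathbb N_0^N$ if, for each $j$, it has $a_j$ factors that are components of $u_j$, and $b_j$ factors that are first or second derivatives of such components. We always write $m=a+b$ and require $|m|\ge2$. A \emph{pattern} $\E=(\E_1,\dots,\E_N)$ is a list of finite nonempty sets of types. We say that $F$ \emph{belongs to} $\E$ if, near the origin, each component of $F_i$ is a finite sum of monomials with types in $\E_i$, multiplied by smooth functions. Each entry of Table 1 corresponds to a pattern with $N=1$.

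Put $\nu=(n-1)/2$. Put $\gamma=n-1$ for even $n$ and $\gamma=\infty$ for odd $n$; a condition involving $\gamma=\infty$ is void. Let $\kappa=\kappa(\E)$ be the supremum of those $\tau\ge0$ for which there are $\xi,\eta\in\R^N$ such that, for all $i$ and all $(a,b)\in\E_i$,
\begin{align}
&0\le\xi_i\le1+\nu\tau,\qquad 0\le\eta_i\le1+\gamma\tau,\label{L1}\\
&\xi_i\le m\cdot\xi-\tau,\qquad \eta_i\le m\cdot\xi-\tau,\label{L2}\\
&\eta_i\le m\cdot\eta+(|b|-2)\tau.\label{L3}
\end{align}
One should think of $\ve^{\xi_i}$ and $\ve^{\eta_i}$ as the sizes of $u_i$ at time $\ve^{-\tau}$, near the light cone and well inside it respectively. Then \eqref{L1} says that $u_i$ is bounded and no smaller than a free wave. The effect of a source on the cone is \eqref{L2}, and that of a source in the interior is \eqref{L3}.

Taking $\xi_i=\eta_i=1/2$ shows that $\kappa>0$. By linear programming, a finite $\kappa$ is rational and attained. Moreover, $\kappa=\infty$ if and only if the homogeneous system
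\begin{equation}\label{hom}
0\le\alpha_i\le\nu,\quad 0\le\beta_i\le\gamma,\quad
\max(\alpha_i,\beta_i)\le m\cdot\alpha-1,\quad \beta_i\le m\cdot\beta+|b|-2
\end{equation}
has a solution $\alpha,\beta\in\R^N$. For $n\ge4$ it always has one, namely $\alpha_i=\nu$, $\beta_i=2$.

Our first theorem concerns all systems in the class.

\begin{theorem}\label{thm1}
Let $F$ belong to $\E$. There is $c>0$ such that, for all small $\ve$:

\emph{(i)} if $\kappa<\infty$, then $T(\ve)\ge c\,\ve^{-\kappa}|\log\ve|^{-3\kappa}$;

\emph{(ii)} if $\kappa=\infty$, then $T(\ve)\ge\exp(c\ve^{-1/3})$;

\emph{(iii)} if \eqref{hom} has a solution with all inequalities strict, then $T(\ve)=\infty$.

\noindent On these time intervals $|u|\le1$. The constants are uniform for $(f,g)$ in a bounded subset of $C_0^\infty$.
\end{theorem}

Secondly, the exponent is sharp for every pattern. Let $\mathcal P_d$ be the finite dimensional space of semilinear systems with $u_i\in\C^d$ in which $F_i$ is a complex polynomial in $(u,Du)$ whose monomials have types in $\E_i$. Given $F\in\mathcal P_d$ and $(f,g)$, let $T^*(\ve)$ be the supremum of the times up to which, for every complex $|z|\le\ve$, the solution with data $z(f,g)$ exists and satisfies $|u|\le1$.

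\begin{theorem}\label{thm2}
Let $\E$ be any pattern with $\kappa<\infty$.

\emph{(i)} There are a real semilinear system belonging to $\E$ and two sets of data $(f,g)$, $(f',g')$ with the following property. If $T_\theta(\ve)$ is the life span for the data $\ve\cos\theta\,(f,g)+\ve\sin\theta\,(f',g')$, then $\inf_\theta T_\theta(\ve)=\ve^{-\kappa+o(1)}$ as $\ve\to0$.

\emph{(ii)} For every sufficiently large $d$ there are data $(f,g)$ such that $T^*(\ve)=\ve^{-\kappa+o(1)}$ for Lebesgue almost every $F\in\mathcal P_d$.
\end{theorem}

For systems with a sign, scalar blocks and fixed data suffice. Let $\kappa^+\ge\kappa$ be the value of the program in which \eqref{L3} is imposed only on the types with $b=0$.

\begin{theorem}\label{thm3}
Let $n\in\{2,3\}$, $d_i=1$, and
$$F_i=\sum_{(a,b)\in\E_i}c_{i,a,b}\prod_j u_j^{a_j}(\p_tu_j)^{b_j},\qquad c_{i,a,b}>0 .$$
Assume that all $b_j$ are even and that each $F_i$ contains a pure power of $u_i$. Let $f=0$, and let each $g_i$ be radial, positive for $|x|<1$ and zero for $|x|\ge1$. Then $T(\ve)\le\ve^{-\tau}$ for every $\tau>\kappa^+$ and all small $\ve$. In particular $T(\ve)=\ve^{-\kappa+o(1)}$ if $\kappa^+=\kappa<\infty$, which covers all such systems without derivatives for which $\kappa$ is finite.
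\end{theorem}

\begin{remark}
For $N=1$ the program returns all the powers in Table 1, now also for vector-valued $u$, and Theorem \ref{thm1}(iii) returns all the entries $\infty$. For example, when $n=2$ a cubic term gives $\eta\le3\xi-\tau\le3+\tau/2$ and $u^4$ gives $3\eta\ge2\tau$, whence $\tau\le18$. In general, the inequality $\tau\le\kappa$ is a nonnegative combination of at most $2N+1$ constraints, one of which comes from \eqref{L1}. So at most $2N$ types take part in a combined effect. For a scalar equation, no more than two terms can cooperate to produce a power life span.
\end{remark}

\begin{remark}
Systems have infinitely many exponents. For $n=2$ and $N\ge2$, the system
$$\Box u_1=u_1(\p_tu_1)^2+u_1^5,\quad \Box u_j=u_{j-1}^5+u_j^5\ \ (1<j<N),\quad \Box u_N=u_{N-1}^5+u_N^4$$
has $\kappa=\kappa^+=18\cdot5^{N-1}$, attained at $\xi_j=1+\tau/2$, $\eta_j=3\cdot5^{j-1}+\tau/2$. For $n=3$ and an integer $p\ge2$, the system
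$$\Box u_1=(\p_tu_1)^2+u_1^3,\qquad \Box u_2=u_1^2+u_2^p$$
has $\kappa=\kappa^+=2(p-1)$, attained at $\xi_j=1+\tau$, $\eta=(2+\tau,4)$. Thus a term of arbitrarily high degree can decide the life span. In both examples Theorem \ref{thm3} gives blow up at time $\ve^{-\kappa+o(1)}$.
\end{remark}

\begin{remark}
Table 1 shows that some logarithm is needed in Theorem \ref{thm1}(i). We do not determine its best power, nor the exact life span when \eqref{hom} is solvable but not strictly. A pattern does not record null structure or defocusing signs, so an individual system may live longer than its class.
\end{remark}

Condition \eqref{hom} is of the kind proposed in \cite{Kad}, and weights depending on $t$ and $t-|x|$ go back to John \cite{J}. We also use Tataru's reduction to hyperbolic space \cite{T}, energies weighted in $t-|x|$ as in \cite{LR}, and the testing of an analytic solution map on a single Picard iterate, as in \cite{BT}. The main difficulty in Theorem \ref{thm2} is that derivatives have no sign inside the cone, so the usual comparison arguments are not available. We extract from the optimal solution of the program a sequence of iterates and show that no cancellation occurs in them.

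Section 2 contains the linear estimates. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections 3, 4 and 5.

\section{Preliminaries}

Write $r=|x|$, $\omega=x/r$ and $q=t-r$. Until Section 5 we translate time so that the data are given at $t=t_0\ge2$ and supported in $r\le t_0-1$. Solutions are then supported in $K=\{t\ge t_0,\ q\ge1\}$. We denote by $\Box^{-1}G$ the solution of $\Box v=G$ with zero data.

Let $Z$ run over the translations, rotations, boosts and the scaling field, and put $|v|_k=\sum_{|I|\le k}|Z^Iv|$. Recall from \cite{H} that $[\Box,Z]$ is $0$ or $2\Box$, that $[Z,\p]$ is a combination of translations, and that
\begin{equation}\label{vf}
q|Dv|+t|(\p_t+\p_r)v|\le C|v|_1\quad\text{in }K.
\end{equation}
Our weights are
$$W_{\alpha,\beta}(t,q)=(q/t)^{\alpha}q^{-\beta}.$$
Under multiplication their indices add, and in $K$ they decrease in each index. Note that $q^{-1}=W_{0,1}$ and $t^{-1}=W_{1,1}$. A free wave with $C_0^\infty$ data satisfies
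\begin{equation}\label{free}
|v|_k\le CW_{\nu,\beta}\quad\text{for every finite }\beta\le\gamma .
\end{equation}
For dyadic $1\le R\le T$ let $Q_{T,R}=K\cap\{T\le t<2T,\ R\le q<2R\}$. Its measure is $O(T^nR)$. Set
$$[G]_{T,R}=(T^nR)^{-1/2}\|G\|_{L^2(Q_{T,R})},\qquad [G]=\sup_{T,R}\,[G]_{T,R}.$$

\begin{lemma}\label{lin}
Let $\alpha\le\min(\nu,\alpha'-1)$ and $\beta\le\min(\gamma,\alpha'-1,\beta'-2)$. If $G$ is supported in $K$ and $v=\Box^{-1}G$, then
$$\Big[\frac{|v|+q|Dv|}{(\log t)^3\,W_{\alpha,\beta}}\Big]\le C\Big[\frac{G}{W_{\alpha',\beta'}}\Big].$$
\end{lemma}

\begin{proof}
Assume $[G/W_{\alpha',\beta'}]\le1$. Only the $O(\log^2T)$ blocks $Q_{T',R'}$ with $T'\le T$ and $R'\le R$ influence $Q_{T,R}$. It therefore suffices to take $G$ supported in one of them and to prove $[|v|+q|Dv|]_{T,R}\le C\log T\;W_{\alpha,\beta}(T,R)$. Put $S=T'R'[G]_{T',R'}$, so that
\begin{equation}\label{S}
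S\le CW_{\alpha'-1,\beta}(T',R')\le CT'^{-\beta}.
\end{equation}

Let $\rho=(t^2-r^2)^{1/2}$, $\sigma=\log\rho$ and $w=\rho^\nu v$. On $\R_\sigma\times\mathbb H^n$ we have
$$w_{\sigma\sigma}-(\Delta_{\mathbb H}+\nu^2)w=\rho^{\nu+2}G,$$
and the volume element is $\rho^{-n-1}dt\,dx$. On $Q_{T,R}$ we have $\rho^2\approx TR$, so $\sigma$ ranges over an interval of bounded length. Hence $\int\|\rho^{\nu+2}G\|_{L^2(\mathbb H^n)}d\sigma\le CT'^\nu S$. Since $-\Delta_{\mathbb H}\ge\nu^2$, the energy inequality bounds $\|w_\sigma\|^2$ and $\|\nabla w\|^2-\nu^2\|w\|^2$ by $C(T'^\nu S)^2$. Integrating $w_\sigma$, we obtain
$$\|w\|+\|w_\sigma\|+\|\nabla w\|\le C(1+\sigma)T'^\nu S .$$
An orthonormal frame adapted to the hyperboloid differs from the standard frame by a boost of norm $O(t/\rho)$. Thus $q|Dv|\le C(|v_\sigma|+|\nabla_{\mathbb H}v|)$, and
\begin{equation}\label{block}
[|v|+q|Dv|]_{T,R}\le C\log T\,(T'/T)^\nu S .
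\end{equation}

Suppose $R\le T'$. The middle term of \eqref{S} increases with $R'$, so
$$(T'/T)^\nu S\le C(T'/T)^\alpha W_{\alpha,\beta}(T',R)=CW_{\alpha,\beta}(T,R).$$
If $T'<R<8T'$, then $(T'/T)^\nu S\le C(R/T)^\nu R^{-\beta}\le CW_{\alpha,\beta}(T,R)$.

Finally let $R\ge8T'$. For odd $n$, $v=0$ on $Q_{T,R}$ by Huygens' principle. For even $n$ the fundamental solution is $c(t^2-r^2)^{-\nu}$ inside the cone. Since $\beta\le n-1$, on $Q_{T,R}$ we get
$$|v|+q|Dv|\le C(TR)^{-\nu}\|G\|_{L^1}\le C(TR)^{-\nu}T'^{\,n-1-\beta}\le C(R/T)^\nu R^{-\beta}.\qedhere$$
\end{proof}

\begin{lemma}\label{sob}
Let $s\ge t_0+1$, $W=W_{\alpha,\beta}$, and let $v$ be smooth and supported in $K$. Then $\sup_{t\le s}|v|/W\le C[1_{t\le s}|v|_n/W]$, with $C$ independent of $s$.
\end{lemma}

\begin{proof}
Near a point of $Q_{T,R}$ use the coordinates $(t/T,q/R,\omega)$ if $q\le t/2$, and $(t/T,x/T)$ otherwise. Derivatives of order $j$ in these coordinates are bounded by $C|v|_j$, and the volume element is comparable to $T^nR$. The point lies in a coordinate box of fixed size that is contained in $\{t_0\le t\le s\}$ and meets only neighboring blocks. Apply $H^n\subset L^\infty$ on this box.
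\end{proof}

For $n=2,3$ the fundamental solution is $(2\pi)^{-1}E(t^2-r^2)$, where $E(s)=s_+^{-1/2}$ and $E(s)=\delta(s)$ respectively. Writing the source point as $(q'+\lambda,\lambda\omega')$ gives
\begin{equation}\label{ray}
\Box^{-1}G=\frac1{2\pi}\int_{q'<q}\int_{S^{n-1}}\int_0^\infty E\big(2\ell(\lambda_*-\lambda)\big)\,G(q'+\lambda,\lambda\omega')\,\lambda^{n-1}\,d\lambda\,d\omega'\,dq',
\end{equation}
where $\ell=t-q'-x\cdot\omega'$ and $\lambda_*=((t-q')^2-r^2)/(2\ell)$.

\section{The proof of Theorem \ref{thm1}}

Fix real numbers $\alpha_i\le\nu$ and $\beta_i\le\gamma$, and put
$$A_i=\ve W_{\alpha_i,\beta_i},\qquad B_i=\ve W_{\max(\alpha_i,\beta_i)+1,\,\beta_i+2}\le\frac{A_i}{tq},\qquad A^m=\prod_jA_j^{m_j}.$$
We treat two situations together:

(A) $t_0+1<T_*<\infty$ and $\mu=(\log T_*)^{-3}$;

(B) $T_*=\infty$ and $\mu=t^{-\delta}$, where $0<\delta\le\min_i\min(\nu-\alpha_i,\gamma-\beta_i)$.

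\begin{proposition}\label{prop}
There is $c_0>0$, independent of $\ve$ and $T_*$, with the following property. If
\begin{equation}\label{super}
A_i\le c_0,\qquad q^{-|b|}A^m\le c_0\,\mu B_i\qquad\text{for all $i$ and all }(a,b)\in\E_i
\end{equation}
in $K\cap\{t<T_*\}$, then the solution exists for $t<T_*$ and $|u|\le1$ there.
\end{proposition}

\begin{proof}
Choose an integer $L\ge1$ with $L\ge\frac12+\beta_i-\alpha_i$ for all $i$, and let $k=L+n+2$. We use the standard local existence and continuation theory \cite{H,LZ}. It applies because differentiating \eqref{sys} in $x$ gives a symmetric quasilinear system. We make the bootstrap assumption
\begin{equation}\label{boot}
|u_i|_{k+2}\le MA_i\quad\text{for }t_0\le t\le s,
\end{equation}
where $t_0+1\le s<T_*$. If $M$ is large and $c_0$ is small, it holds for $s=t_0+1$ by the local theory. Below, $C$ is independent of $M$, while $C_M$ may depend on it. We take $c_0$ small depending on $M$. Put
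$$H_j=\sum_i\sum_{|I|\le j}A_i^{-1}\big(|Z^Iu_i|+q|DZ^Iu_i|\big).$$

\emph{Step 1: the nonlinear terms.} Let $|I|\le j\le2k$ and expand $Z^IF_i$. Each term is a bounded function times the factors of a monomial with type in $\E_i$, and possibly further factors from differentiating its coefficient. The vector fields are distributed among these factors.

Single out the factor carrying the most vector fields. Each of the others carries at most $k$. By \eqref{boot} and \eqref{vf}, such a factor from the block $u_l$ is at most $C_MA_l$ if undifferentiated, and at most $C_MA_l/q$ if differentiated. The chosen factor is bounded by
$$CA_lH_j,\qquad CA_lq^{-1}H_j,\qquad\text{or}\qquad CA_lq^{-2}H_{j+1},$$
according as it has zero, one or two derivatives. For the further factors we use $A_l\le1$. By \eqref{super},
\begin{equation}\label{NL}
|\Box Z^Iu_i|\le C_Mc_0\,\mu B_i\,(H_j+q^{-1}H_{j+1}),\qquad |I|\le j\le2k .
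\end{equation}
Let $h_i=\p F_i/\p(D_xDu_i)$. Each of its terms lacks at most one differentiated factor of $u_i$ from a monomial with type in $\E_i$. Hence
\begin{equation}\label{h}
|h_i|+|Dh_i|\le C_Mc_0\,\mu B_i\,q/A_i\le C_Mc_0\,\mu/t .
\end{equation}
The quantity $H_{2k+1}$ is needed in \eqref{NL} only when $2k$ fields fall on one second derivative. These terms add up to $h_i\cdot Z^ID_xDu_i$. Commuting $Z^I$ through $D_xD$ and using \eqref{h}, we find
\begin{equation}\label{top}
|(\Box-h_i\cdot D_xD)Z^Iu_i|\le C_Mc_0\,\mu\,\frac{A_i}{tq}\,H_{2k},\qquad|I|\le2k .
\end{equation}

\emph{Step 2: the top order, with a loss of $q^L$.} Let $\Lambda_i=t^{-\nu}q^{1/2-L}/A_i$. This is $\ve^{-1}$ times a nonpositive power of $t$ and a nonpositive power of $q$. If that power of $q$ is $q^{-p}$, then $\p_r(q^{-2p-1}r^{n-1})\ge q^{-2p-2}r^{n-1}$. Integration by parts gives Hardy's inequality
$$\|\Lambda_iv/q\|_{L^2_x}\le2\|\Lambda_i\p_rv\|_{L^2_x}.$$
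Therefore $\|t^{-\nu}q^{-1/2-L}H_{2k}\|_{L^2_x}^2\le C\mathcal N(t)$, where
$$\mathcal N(t)=\sum_i\sum_{|I|\le2k}\|\Lambda_iDZ^Iu_i\|^2_{L^2_x}.$$

Multiply the equation in \eqref{top} by $\Lambda_i^2\p_tv$, where $v=Z^Iu_i$, and integrate by parts. In the terms from $\Box$, the $q$-derivative of $\Lambda_i^2$ multiplies $\frac12|Dv|^2+v_t\cdot v_r\ge0$, and its explicit $t$-derivative multiplies $\frac12|Dv|^2$. Both have the favorable sign. By the symmetry of $h_i$, the terms from $h_i$ give a small correction to the energy, and errors bounded by $C(|h_i|+|Dh_i|)\Lambda_i^2|Dv|^2$. Using \eqref{h} and \eqref{top}, we obtain
$$\mathcal N(t)\le C+C_Mc_0\int_{t_0}^t\mu\,\mathcal N\,\frac{dt'}{t'} .$$
In both (A) and (B), $\int_{t_0}^{T_*}\mu\,dt/t\le C$. Hence $\mathcal N\le C$ if $c_0$ is small. Integrating over a block gives
\begin{equation}\label{XL}
[1_{t\le s}\,q^{-L}H_{2k}]\le C .
\end{equation}

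\emph{Step 3: removing the loss.} Put $X_l=[1_{t\le s}\,q^{-l}H_{2k-L+l}]$ for $0\le l\le L$. For $l<L$, apply Lemma \ref{lin} to \eqref{NL}, with the source cut off at $t=s$ and with
$$(\alpha,\beta)=(\alpha_i,\beta_i-l),\qquad(\alpha',\beta')=(\max(\alpha_i,\beta_i)+1,\ \beta_i-l+2).$$
In case (B), add $\delta$ to all four indices. In either case $\mu$ absorbs $(\log t)^3$. The free part of $Z^Iu_i$ is handled by \eqref{vf} and \eqref{free}. We get
$$X_l\le C+C_Mc_0(X_l+X_{l+1}).$$
Starting from \eqref{XL}, we conclude that $X_0\le C$. Since $2k-L=k+2+n$, Lemma \ref{sob} gives $|u_i|_{k+2}\le C_0A_i$ with $C_0$ independent of $M$. Choosing $M\ge2C_0$ improves \eqref{boot}. Together with the bound on $\mathcal N$, this continues the solution up to $T_*$.
\end{proof}

We now prove Theorem \ref{thm1}. If $\kappa<\infty$, take a solution of \eqref{L1}--\eqref{L3} with $\tau=\kappa$, and set
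$$\alpha_i=(\xi_i-1)/\kappa,\qquad\beta_i=(\eta_i-1)/\kappa .$$
The quantities $A_i$ and $q^{-|b|}A^m/B_i$ are products of powers of $t$ and $q$. Their maxima over $1\le q\le t\le T_*$ are thus attained at $(t,q)=(1,1)$, $(T_*,1)$ or $(T_*,T_*)$. When $\ve=T_*^{-1/\kappa}$, the inequalities \eqref{L1}--\eqref{L3} show that all these values are at most $1$. Both quantities are homogeneous in $\ve$ of degree at least one. Hence \eqref{super} holds in case (A) as soon as $\ve T_*^{1/\kappa}(\log T_*)^3\le c_0$. This proves (i).

If $\kappa=\infty$, take $\alpha,\beta$ from \eqref{hom}. Both quantities are then at most $\ve$ throughout $K$, so $\ve(\log T_*)^3\le c_0$ suffices. This proves (ii). If \eqref{hom} is strict, the second quantity is at most $\ve t^{-\delta}$ for some $\delta>0$, and case (B) gives (iii). \qed

\section{The proof of Theorem \ref{thm2}}

The lower bounds follow from Theorem \ref{thm1}, so we prove the upper bounds. Since $\kappa<\infty$, we have $n\in\{2,3\}$.

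\subsection{Optimal trees}

An \emph{$i$-tree} $\T$ is either a leaf, or a root of type $(a,b)\in\E_i$ with $|m|$ subtrees $\T_l$. In the second case $m_j$ of the subtrees are $j$-trees, and $b_j$ of these are marked. We call $i$ the color of the root, and write $k(\T)$ for the number of leaves. For a leaf put $\alpha=\nu$ and $\beta=\gamma$. Otherwise put
\begin{equation}\label{rates}
\begin{gathered}
\alpha^*=\sum_l\alpha(\T_l)-1,\qquad\beta^*=\sum_l\beta(\T_l)+|b|-2,\\
\alpha(\T)=\min(\nu,\alpha^*),\qquad\beta(\T)=\min(\gamma,\alpha^*,\beta^*).
\end{gathered}
\end{equation}
These numbers lie in $\frac12\mathbb Z\cup\{\infty\}$.

To \emph{realize} $\T$, attach to each leaf a real free wave supported in $K$. At each other vertex put $v=\Box^{-1}G$, where $G$ is a constant multilinear function of the functions of the unmarked subtrees and the gradients of those of the marked ones. Induction with \eqref{vf}, \eqref{free} and Lemmas \ref{lin} and \ref{sob} gives
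\begin{equation}\label{upper}
|v|_j\le C_{j,\delta}\,t^\delta\,W_{\alpha(\T),\beta(\T)}\qquad\text{for all $j$ and all }\delta>0 .
\end{equation}
Here $\beta=\infty$ stands for any finite number.

Put $\xi(\T)=k(\T)+\kappa\alpha(\T)$ and $\eta(\T)=k(\T)+\kappa\beta(\T)$. By induction, these are at least the $i$th coordinates of any solution of \eqref{L1}--\eqref{L3} with $\tau=\kappa$. So they are nonnegative. As $\kappa$ is rational, they attain finite minima $\xi_i$ and $\eta_i$ over all $i$-trees. Grafting minimizers onto a root shows that these minima again solve \eqref{L1}--\eqref{L3} with $\tau=\kappa$. We call the minimizers \emph{$\xi$-optimal} and \emph{$\eta$-optimal}.

A tree other than a leaf has $k\ge2$. Comparing with \eqref{L1}--\eqref{L3}, we see the following.

If such a tree is $\xi$-optimal, then $\alpha=\alpha^*\le\nu-\frac12$ and its subtrees are $\xi$-optimal. If it is $\eta$-optimal, then $\beta<\gamma$ and one of two cases occurs:

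(a) $\beta=\beta^*$, and its subtrees are $\eta$-optimal;

(b) $\beta=\alpha^*<\beta^*$, and its subtrees are $\xi$-optimal.

\noindent A leaf can be $\eta$-optimal only if $n=2$.

For each inequality in \eqref{L2} and \eqref{L3} that is an equality at $(\kappa,\xi,\eta)$, draw an arrow from the variable on its left to every variable occurring on its right.

\begin{lemma}\label{cycle}
Either some $\eta_i=0$, or the arrows contain a cycle. A cycle consists only of $\xi$ variables or only of $\eta$ variables.
\end{lemma}

\begin{proof}
Suppose that all $\eta_i>0$ and that there is no cycle. Then all $\xi_i>0$ too, because a tree with $\xi(\T)=0$ has $\alpha=\alpha^*\ge\beta$. Give each variable a positive integer height $h$ that decreases along arrows, and let $P=\max(|m|+2)$. Increase $\tau$ by $s$ and decrease each variable by $sP^h$. In each equality the left side drops by $sP^h$, and the right side by at most $s(|m|P^{h-1}+2)\le sP^h$. The other constraints persist for small $s>0$. This contradicts the definition of $\kappa$. The last assertion holds because no arrow leads from a $\xi$ variable to an $\eta$ variable.
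\end{proof}

\subsection{Nonvanishing near the cone}

Write $v\sim t^{-\alpha}\phi$ if $|t^\alpha v-\phi(q,\omega)|\le Ct^{-1/4}q^C$ in $K$ for some $C$. All our functions have polynomial bounds, so this needs checking only for $q\le t^{1/2}$ and large $t$. A function of $q\in\R$ is a \emph{symbol of order $p$} if its $j$th derivative is $O((1+|q|)^{p-j+\delta})$ for all $j$ and all $\delta>0$.

Let $\psi$ be the radial free wave with data $(0,g_0)$ at $t=0$, where $0\le g_0\not\equiv0$ is supported in the unit ball. Its Friedlander radiation field $\Psi(q)$ is a nonzero symbol of order $\nu-\gamma$ that vanishes for $q\le-1$. Up to errors $O(t^{-\nu-1}(1+|q|)^C)$, we have $\psi=t^{-\nu}\Psi(q)$, and $\p_t$, $\p_1$ act on this expression as $\p_q$, $-\omega_1\p_q$; see \cite[Section 6.2]{H}.

We realize a $\xi$-optimal tree by scalar functions. A leaf is a delayed wave $\p_t\psi(t-s,x)$, and its \emph{profile} is $\phi=\Psi'(q-s)$. At another vertex let $e_l=1$ for marked subtrees and $e_l=0$ for the rest, and set
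\begin{equation}\label{prof}
G=\prod_l\p_t^{e_l}v_l,\qquad\Phi=\prod_l\phi_l^{(e_l)},\qquad\phi(q)=\frac1{2(\nu-\alpha)}\int_{-\infty}^q\Phi .
\end{equation}
Delaying all the leaves of a subtree equally translates its profile. Only finitely many different leaves will be used. After choosing them, we add a common large delay and take $t_0$ large, so that they are all supported in $K$.

\begin{lemma}\label{wave}
For a $\xi$-optimal tree, $v\sim t^{-\alpha}\phi$ and $v_t\sim t^{-\alpha}\phi'$. The profile $\phi$ is a symbol of order $\alpha-\beta$ vanishing near $-\infty$, and the delays can be chosen so that $\phi\not\equiv0$. If $\p_t\psi$ is replaced by $(\p_t-\p_1)\psi$ at one leaf, then $\phi$ is multiplied by $1+\omega_1$.
\end{lemma}

\begin{proof}
We use induction; leaves are clear. The function $\Phi$ has order $\alpha^*-\beta^*-1$, so $\phi$ has order $\max(0,\alpha^*-\beta^*)=\alpha-\beta$. Each factor of $\Phi$ is not identically zero, so we may translate the factors to make them all nonzero at one point.

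Next, $G\sim t^{-\alpha-1}\Phi$. By \eqref{upper}, for $q\le t/2$,
\begin{align*}
(\p_t+\p_r)(\p_t-\p_r)(r^\nu v)&=r^\nu G+r^{\nu-2}\big(\Delta_\omega+\nu(1-\nu)\big)v\\
&=t^{\nu-\alpha-1}\Phi+O(t^{\nu-\alpha-5/4}q^C).
\end{align*}
Integrate along the outgoing ray from time $\max(t_0,2q)$. Since $\nu-\alpha\ge\frac12$, this gives
$$(\p_t-\p_r)(r^\nu v)=2t^{\nu-\alpha}\phi'+O(t^{\nu-\alpha-1/4}q^C).$$
By \eqref{vf} and \eqref{upper}, $(\p_t+\p_r)(r^\nu v)$ is within this error. Hence $v_t\sim t^{-\alpha}\phi'$. Integrating in $t$ from $q=1$ gives $v\sim t^{-\alpha}\phi$. The same argument carries along the factor $1+\omega_1$.
\end{proof}

\subsection{Nonvanishing inside the cone}

For a realization $v$ of a tree with finite $\beta$, put $v^T(t,x)=T^\beta v(Tt,Tx)$. Let $\mathcal B$ be a closed ball in $\{r<t<1\}$. Call a family $h^T$ \emph{tame} if each of its derivatives, including that of order zero, is $O(T^\delta)$ on $\mathcal B$ for every $\delta>0$. By \eqref{vf} and \eqref{upper}, $v^T$ is tame.

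Call a tame family \emph{nondegenerate} if, for any $T_j\to\infty$ and any balls $\mathcal B_j\subset\mathcal B$ of radius $T_j^{-o(1)}$, we have $\sup_{\mathcal B_j}|h^{T_j}|\ge T_j^{-o(1)}$. The gradient bound then yields a smaller ball, again of radius $T_j^{-o(1)}$, on all of which such a lower bound holds. In particular $\|h^T\|_{L^2(\mathcal B)}\ge T^{-o(1)}$. We need two further properties.

(N1) A tensor product of nondegenerate families is nondegenerate. Indeed, pass to a smaller ball once for each factor.

(N2) If $h^T$ is tame and $Ph^T$ is nondegenerate for a constant coefficient differential operator $P$, then $h^T$ is nondegenerate. Indeed, a bound $|h^{T_j}|\le T_j^{-\theta}$ on $\mathcal B_j$ would give $|Ph^{T_j}|\le T_j^{-\theta/2+o(1)}$ there by interpolation.

\begin{lemma}\label{int}
Any finite collection of $\eta$-optimal trees can be realized so that, on a common ball $\mathcal B$, all the families $v^T$ and $Dv^T$ are nondegenerate.
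\end{lemma}

\begin{proof}
We first show that, for leaves and in case (b), one can arrange that $v^T$ converges in $C^1_{\rm loc}(\{r<t\})$ to a nonconstant real analytic function $V$. At a leaf $n=2$, and a delayed copy of $\psi$ gives $V=c(t^2-r^2)^{-1/2}$.

In case (b), realize the subtrees by Lemma \ref{wave} and define $G$ and $\Phi$ by \eqref{prof}. Now $\Phi$ has order $\alpha^*-\beta^*-1\le-\frac32$. We claim that the delays can be chosen so that $\int\Phi\,dq\ne0$.

Write $\Phi=\Phi_1(q)\Phi_2(q-s)$, where $\Phi_1$ is the first factor and $\Phi_2\not\equiv0$ is the product of the others, suitably translated. Suppose that the integral vanishes for all $s$. Integrate in $s$ against a function whose Fourier transform is in $C_0^\infty(\R\setminus\{0\})$. Fubini's theorem applies because the two orders add up to less than $-1$. The Fourier transform of a symbol is smooth off the origin, so we obtain
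$$\widehat\Phi_1(-\zeta)\,\widehat\Phi_2(\zeta)=0\qquad(\zeta\ne0).$$
One of the two transforms therefore vanishes on an interval. But $\Phi_1$ and $\Phi_2$ are nonzero and supported in half-lines. Their transforms are boundary values of nonzero holomorphic functions in a half-plane, and cannot vanish on an interval. This proves the claim.

Now modify one leaf as in Lemma \ref{wave}. Let $G_0=r^{-\beta-1}(1+\omega_1)\Phi(q)$ in $K\cap\{q\le t^{1/2}\}$, and $G_0=0$ elsewhere. By Lemma \ref{wave} and \eqref{upper}, for every $\delta>0$,
$$|G-G_0|\le Ct^{-\beta-1}\min\big(t^{-1/4}q^C,\ C_\delta t^\delta q^{-3/2}\big).$$
Take a geometric mean with small weight on the first bound, and then take $\delta$ small. This gives $|G-G_0|\le CW_{\beta+1+\theta,\,\beta+2+\theta}$ for some $\theta>0$. Since $\beta<\gamma$, Lemma \ref{lin} shows that $G-G_0$ contributes a negative power of $T$ to $v^T$ in $L^2_{\rm loc}$.

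Insert $G_0$ into \eqref{ray} at the point $(Tt,Tx)$, with $(t,x)$ in a compact subset of $\{r<t\}$. Then $\ell\approx\lambda_*\approx T$. The integral of $E(2\ell(\lambda_*-\lambda))\lambda^{n-2-\beta}$ over $\lambda>0$ equals $c\,\ell^{-\nu}\lambda_*^{\nu-\beta}$ with $c>0$; for $n=2$ it converges because $\beta<1$.

The range $q'>T^{1/4}$ contributes a negative power of $T$ to $v^T$, by the decay of $\Phi$. For $q'\le T^{1/4}$, the cutoff in $G_0$ removes only values $\lambda\le CT^{1/2}$. This has no effect if $n=3$, and has relative effect $O(T^{-(1-\beta)/2})$ if $n=2$. In this range $\ell$ and $\lambda_*$ equal their values at $q'=0$ up to a relative error $O(T^{-3/4})$. Consequently $v^T-V$ is bounded in $L^2_{\rm loc}$ by a negative power of $T$, where
$$V=c\,(t^2-r^2)^{\nu-\beta}\int_{S^{n-1}}(t-x\cdot\omega')^{\beta-2\nu}(1+\omega_1')\,d\omega',\qquad c\ne0 .$$
Interpolation with the tame bounds gives convergence in $C^1_{\rm loc}$. The function $V$ is analytic, and $V(t,0)=c't^{-\beta}$ with $c'\ne0$. If $\beta=0$, then $\p_1V(t,0)\ne0$. So $V$ is not constant.

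Choose $\mathcal B$ so that none of the finitely many functions $V$ and $DV$ has a zero on it. This settles the leaves and case (b). In case (a), let $G$ be the full tensor product of the functions $v_l$ for unmarked subtrees and $Dv_l$ for marked ones. Since $\beta=\beta^*$, $\Box v^T$ is exactly the corresponding product of the $v_l^T$ and $Dv_l^T$. It is nondegenerate by induction and (N1). By (N2), so are $v^T$ and $Dv^T$.
\end{proof}

\subsection{Construction of the system}

Write $\|v\|_T=T^{-(n+1)/2}\|v\|_{L^2(\{t_0\le t\le T\})}$. For $F\in\mathcal P_d$ and data $z(f,g)$, let $u^{(k)}$ be the coefficient of $z^k$ in the formal solution.

\begin{lemma}\label{model}
There are $d_0$, $F^0\in\mathcal P_{d_0}$ and data $(f,g)$ such that the solution is global for every $z\in\C$ and entire in $z$. Moreover, for each $\tau>\kappa$ there is $k\ge1$ such that
\begin{equation}\label{grow}
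\|u^{(k)}\|_T\ge T^{k/\tau}\qquad\text{for all large }T .
\end{equation}
\end{lemma}

\begin{proof}
A finite collection of realized trees defines a triangular system. It has one unknown for each vertex, placed in the block of its color, and nonzero data only at the leaves. We complexify it and add zero components to make the blocks equal in size. The solution at the root of $\T$ is $z^{k(\T)}v$.

If some $\eta_i=0$, use one $\eta$-optimal $i$-tree, realized by Lemma \ref{int}. Then $\beta=-k/\kappa$, so $\|u^{(k)}\|_T\ge T^{k/\kappa-o(1)}$, which gives \eqref{grow}.

Otherwise Lemma \ref{cycle} gives a cycle. Let its colors be $i_0,\dots,i_p=i_0$, with arrows from $i_j$ to $i_{j-1}$. The $j$th arrow comes from a type in $\E_{i_j}$ with a distinguished factor of color $i_{j-1}$. Below, ``optimal'' means $\xi$-optimal or $\eta$-optimal, according to the kind of cycle.

Fill the other factors of this type with realized optimal trees, and let $Y_j$ be their product, with derivatives on the marked factors. Let $Y_0$ be a realized optimal $i_0$-tree, differentiated if the distinguished factor of the first type is. To the triangular system for all these trees we add unknowns $w_j$ in the blocks $i_j$, with zero data and $w_0=w_p$, satisfying
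\begin{equation}\label{loop}
\Box w_j=\Gamma(Y_j)\big(P_jw_{j-1}+\delta_{j1}Y_0\big),\qquad 1\le j\le p .
\end{equation}
Here $P_j$ is the identity if the distinguished factor is undifferentiated. The remaining choices are as follows.

For a $\xi$ cycle, all functions are scalar, $\Gamma(Y)=Y$, and every derivative is $\p_t$. We choose the delays so that the profiles of $Y_0,\dots,Y_p$ have no zero on a common interval $J$.

For an $\eta$ cycle, we use Lemma \ref{int}, tensor products and full gradients. The $w_j$ take values in a space carrying two real Clifford representations, and large enough to contain the range of $Y_0$. The first gives a linear map $\Gamma$ with $\Gamma(Y)^2=|Y|^2$, so that $|\Gamma(Y)w|\ge c|Y||w|$ for real $Y$. The second gives a constant coefficient first order operator $\mathsf D$ with $\mathsf D^2=\Box$. We take $P_j=\mathsf D$ for a differentiated factor.

The whole system lies in some $\mathcal P_{d_0}$. Since \eqref{loop} is linear in $w$, the solution is global and entire in $z$. The Taylor coefficients of $w$ are the iterates
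$$w^{[1]}=\Box^{-1}\Gamma(Y_1)Y_0,\qquad w^{[l]}=\Box^{-1}\Gamma(Y_l)P_lw^{[l-1]},$$
where the subscripts of $Y_l$ and $P_l$ are reduced modulo $p$ to $\{1,\dots,p\}$. Each $w^{[l]}$ realizes a single tree $\T_l$. The numbers $k_l=k(\T_l)$ increase strictly, so different iterates occur with different powers of $z$. The arrows come from equalities, so every $\T_l$ is optimal, and in the $\eta$ case it falls under (a).

For a $\xi$ cycle, \eqref{prof} shows inductively that neither the profile of $w^{[l]}$ nor its derivative vanishes identically on any subinterval of $J$. By Lemma \ref{wave}, $\|w^{[l]}\|_T\ge c_lT^{-\alpha(\T_l)-(n+1)/2}$ for large $T$.

For an $\eta$ cycle, induction with (N1) shows that $\Box(w^{[l]})^T$ is nondegenerate. By (N2) and $\mathsf D^2=\Box$, so are $(w^{[l]})^T$ and $\mathsf D(w^{[l]})^T$, which continues the induction. Hence $\|w^{[l]}\|_T\ge T^{-\beta(\T_l)-o(1)}$.

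By optimality, $-\alpha(\T_l)=(k_l-\xi_{i_l})/\kappa$ in the first case, and $-\beta(\T_l)=(k_l-\eta_{i_l})/\kappa$ in the second. In both cases $\|u^{(k_l)}\|_T\ge T^{k_l/\kappa-C}$ for large $T$, with $C$ independent of $l$. Taking $l$ large gives \eqref{grow}.
\end{proof}

\emph{Proof of} (i). Regard the system of Lemma \ref{model} as a real system, with data $\ve e^{i\theta}(f,g)$. Adjoin to the first block a scalar unknown $y$ with zero data and
$$\Box y=\Theta(|u|^2)+\Theta(y_t^2).$$
Here $\Theta\ge0$ is smooth, $\Theta(s)=0$ for $s\le1$, and $\Theta(s)=s$ for $s\ge2$. The new terms vanish near the origin, so the system belongs to $\E$.

Suppose the solution exists up to time $2T$. Multiply the last equation by $\chi(t/T)^2$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$ and vanishing near $2$, and integrate over $K$. We get
$$\iint(|u|^2+y_t^2)\chi^2\le CT^{n+1}-\frac2T\iint y_t\chi\chi'\le CT^{n+1}+\iint y_t^2\chi^2 .$$
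Hence $\|u\|_T\le C$. If this holds for every $\theta$, Cauchy's formula gives
\begin{equation}\label{cauchy}
\ve^k\|u^{(k)}\|_T\le C\qquad\text{for all }k .
\end{equation}
For $T=\ve^{-\tau'}$ with $\tau'>\tau>\kappa$, this contradicts \eqref{grow} when $\ve$ is small. So $\inf_\theta T_\theta(\ve)\le2\ve^{-\tau'}$ for every $\tau'>\kappa$ and all small $\ve$.

\emph{Proof of} (ii). Let $d\ge d_0$, and pad $F^0$ and the data with zeros. For fixed $k$ and $T$, the coefficient $u^{(k)}$ is an $L^2$-valued polynomial of degree at most $k$ in $F\in\mathcal P_d$.

The Remez inequality \cite{BG} states that a real polynomial $P\not\equiv0$ of degree at most $k$ on a ball $U$ satisfies $|\{|P|\le\lambda\sup_U|P|\}|\le C_U\lambda^{1/k}$. Take $U\ni F^0$, and apply this to a real linear functional of $u^{(k)}$ that attains the norm at $F^0$. Let $\kappa<\tau<\tau'$, with $k$ as in \eqref{grow}. The set of $F\in U$ with $\|u^{(k)}\|_T<T^{k/\tau'}$ then has measure $O(T^{1/\tau'-1/\tau})$. By the Borel--Cantelli lemma, almost every $F$ satisfies $\|u^{(k)}\|_T\ge T^{k/\tau'}$ for all large dyadic $T$.

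If $T-t_0<T^*(\ve)$, the solution up to time $T$ is holomorphic in $|z|<\ve$ and bounded by $1$, so \eqref{cauchy} holds. Therefore $T^*(\ve)\le C\ve^{-\tau'}$. Letting $\tau$ and $\tau'$ decrease to $\kappa$ along sequences completes the proof. \qed

\section{The proof of Theorem \ref{thm3}}

We return to the initial time $t=0$, and let $\ve\le1$. The solution is radial. On a compact time interval $F_i\ge-C\sum_j(u_j)_-$, because the $b_j$ are even. The fundamental solution is nonnegative, so Gronwall's inequality for $\|u_-\|_\infty$ gives $u_i\ge0$. Hence $F_i\ge0$.

We use the argument of \cite{ZH} in the region $r>t$. The function $w=r^\nu u_i$ satisfies
$$w_{tt}-w_{rr}=r^\nu F_i+\nu(1-\nu)r^{-2}w\ge r^\nu F_i .$$
With $\lambda=r-t>0$, d'Alembert's formula gives
\begin{equation}\label{dal}
2r^\nu\p_tu_i(t,r)\ge\ve\lambda^\nu g_i(\lambda)+\int_0^t(\lambda+s)^\nu F_i(s,\lambda+s)\,ds .
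\end{equation}

Define $\beta^+(\T)$ by the recursion \eqref{rates} for $\beta$, but omit $\beta^*$ from the minimum whenever $b\ne0$. We claim that, for each $i$-tree and each compact interval $J\subset(0,1)$,
\begin{equation}\label{low}
u_i,\ \p_tu_i\ge c\,\ve^kt^{-\alpha}\quad(r-t\in J),\qquad u_i\ge c\,\ve^kt^{-\beta^+}\quad(r\le t/2)
\end{equation}
for $t_1\le t<T(\ve)$. Here $c,t_1>0$ are independent of $\ve$, and the last bound is void if $\beta^+=\infty$.

We argue by induction on the tree. The bound for $\p_tu_i$ comes from the first term of \eqref{dal} if $\alpha=\nu$, and from the integral over $[t/2,t]$ if $\alpha=\alpha^*$. Integrating it over a short time interval, with a slightly larger $J$, gives the bound for $u_i$.

In the interior there are three cases. If $\beta^+=\gamma=1$, use the lower bound $c\ve/t$ for the free wave in two dimensions. If $\beta^+=\alpha^*$, use \eqref{ray} with $-q'\in J$ and $\lambda\ge\lambda_*/2$, where $\ell\approx\lambda_*\approx t$ and $F_i\ge c\ve^kt^{-\alpha^*-1}$. If $b=0$ and $\beta^+=\beta^*$, note that the kernel of $\Box^{-1}$ gives mass at least $ct^2$ to the set $\{(s,y):s\ge t/2,\ |y|\le s/2\}$, on which $F_i\ge c\ve^kt^{-\beta^*-2}$. This proves \eqref{low}.

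Let $\tau>\kappa^+$. Suppose that $k+\tau\beta^+\ge0$ for every tree. Then also $k+\tau\alpha\ge0$, and the infima of these two quantities over $i$-trees solve the program defining $\kappa^+$ at this $\tau$. That is impossible. So some $i$-tree has $k+\tau\beta^+<0$.

Put $T=\frac12\ve^{-\tau}$ and suppose $T(\ve)>2T$. For small $\ve$, \eqref{low} gives $u_i\ge1$ on $\{T/2\le t\le T,\ r\le t/2\}$. Let $u_i^p$ be the pure power in $F_i$, and let $p'=p/(p-1)$. Test the $i$th equation with $\chi(t/T)^{2p'}$, where $\chi\ge0$ is the cutoff used above. The contribution of the data has the favorable sign, so
$$\iint u_i^p\chi^{2p'}\le CT^{-2}\iint u_i\chi^{2p'-2}.$$
By H\"older's inequality, $\iint u_i^p\chi^{2p'}\le CT^{n+1-2p'}$. The left side is at least $cT^{n+1}$, a contradiction for small $\ve$. Hence $T(\ve)\le\ve^{-\tau}$. The last assertion of the theorem follows from Theorem \ref{thm1}. \qed

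\end{document}
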